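\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bx}{\boldsymbol{\xi}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\se}{\sqrt{\epsilon}}
\DeclareMathOperator{\tr}{tr}
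\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title[Brownian rigid spheres in Stokes flow]{Mean-field and small inertia limit of Brownian rigid spheres in Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ rigid spheres of radius of order $1/N$ and inertia $\epsilon$ in a three-dimensional Stokes fluid. The friction is the exact many-body resistance matrix, the thermal noise obeys the fluctuation--dissipation relation, and a short-range steric potential prevents contact. Following an idea of Huang, Lv and Wang for the Cucker--Smale equation, we remove the singular velocity term by a global correction built from the inverse of the nonlocal friction operator. We insert this correction into the relative entropy, average the quadratic remainder using only a bound on the trace of the mobility matrix, and control close encounters by a virial estimate. As a result, the particle system converges to an advection--diffusion equation coupled to the Stokes equations. The relative entropy per particle is of order $\sqrt\epsilon+N^{-1/2}$ on every bounded time interval, with no relation between $\epsilon$ and $N$, no smallness of the interaction and no propagation of a minimal distance. We also prove the corresponding result for inertialess Brownian dynamics.
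\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A colloidal particle in a viscous liquid forgets its velocity long before it has moved appreciably. On longer time scales Newton's law may be replaced by a first-order stochastic equation. This is the Smoluchowski--Kramers approximation, or small inertia limit. A suspension involves a second limit, because the particles are numerous and each of them drags the liquid, and with it all the others. The two limits together should lead from the mechanics of the particles to an advection--diffusion equation coupled to the fluid.

In a fixed dimension, the small inertia limit with position-dependent friction was obtained by Hottovy et al.\ \cite{HMVW}. Carrillo and Choi \cite{CC} combined it with the mean-field limit for deterministic particles with alignment. Recently Huang, Lv and Wang \cite{HLW} treated the distribution-dependent stochastic Cucker--Smale equation, where the friction is the nonlocal operator
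\[
A_\rho h(x)=h(x)+\int\phi(x-x')\big(h(x)-h(x')\big)\rho(\mathrm{d}x')
\]
with a bounded Lipschitz weight $\phi$. They add to the position a correction given by the Neumann series of $A_\rho^{-1}$. This cancels the term of order $\epsilon^{-1/2}$ and leaves a remainder that is quadratic in the velocity and can be averaged.

For rigid particles in a Stokes flow the friction is also nonlocal, but it is implicit, singular and not a sum over pairs. Without noise, H\"ofer \cite{Hof} and Mecherbet \cite{Mec} derived the transport--Stokes system from inertialess spheres under gravity. H\"ofer and Schubert \cite{HS} reached the same system from spheres with small inertia, and H\"ofer, Mecherbet and Schubert \cite{HMS} derived the monokinetic Vlasov--Stokes system. These works control the minimal distance between the particles. For instance, \cite{HS} requires it to be initially much larger than $N^{-2/5}$, and propagates this bound. Such a bound cannot be propagated for Brownian particles.

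With thermal noise much less is known. Donev and Vanden-Eijnden \cite{DV} formally derived an equation for the concentration when the mobility is pairwise additive. Goddard, Pavliotis and Kalliadasis \cite{GPK} studied the overdamped limit in dynamic density functional theory, which rests on closure assumptions. The particle systems of \cite{FLR,GOPR} interact with the fluid through mollified forces. The high friction limits of \cite{GJV,CJ} start from a kinetic equation. H\"ofer, Leocata and Mecherbet \cite{HLM} formulate the fully coupled dynamics of Brownian rigid particles. They regard the derivation of the coupled macroscopic system, in their case for rods, as out of reach, and they derive the elastic stress with frozen centres and independent noises. We know of no derivation of a macroscopic equation from moving Brownian particles with their exact hydrodynamic interaction. The present paper gives one for spheres.

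The spheres have centres $X=(x_i)_{i\le N}$, radius $a$, and translational and scaled angular velocities $V=(V_i)_{i\le N}$, $V_i=(v_i,\omega_i)\in\R^6$. We use the scaling of \cite{HS}, in which $\kappa=6\pi Na>0$ is fixed. The Langevin equation of the suspension \cite{DO,BB} is
\begin{equation}\label{eq:SDE}
\left\{\begin{aligned}
\mathrm{d}x_i&=v_i\dd t,\qquad i=1,\dots,N,\\
\epsilon\,\mathrm{d}V&=\big[-\cR(X)V+\bF(X)-\nabla U(X)\big]\mathrm{d}t+\sqrt2\,\cR(X)^{1/2}\dd\mathbb{B}_t .
\end{aligned}\right.
\end{equation}
Here $\cR$ is the $6N\times6N$ Stokes resistance matrix, $\bF$ comes from an external force $F$ such as gravity, $U$ is a steric potential of range $3a$, and $\mathbb B$ is a standard Brownian motion in $\R^{6N}$. The inertialess model, known as Brownian dynamics with hydrodynamic interactions \cite{EM}, is
\begin{equation}\label{eq:BD}
\mathrm{d}X=\big[M_{\rm t}(\bF-\nabla U)+\dv M_{\rm t}\big](X)\dd t+\sqrt2\,M_{\rm t}(X)^{1/2}\dd\mathbb{B}'_t,
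\end{equation}
where $M_{\rm t}$ is the translational block of the mobility matrix $M=\cR^{-1}$ and $\mathbb B'$ is a Brownian motion in $\R^{3N}$. We prove that both models converge to
\begin{equation}\label{eq:limit}
\left\{\begin{aligned}
&\partial_t\rho+\dv\big(\rho(F+u)\big)=\Delta\rho,\\
&-\Delta u+\nabla p=\kappa\rho F,\qquad \dv u=0\qquad\text{in }\R^3 .
\end{aligned}\right.
\end{equation}

The contributions of the paper are the following.
\begin{description}
\item[(1)] We derive \eqref{eq:limit} from \eqref{eq:SDE} and from \eqref{eq:BD}, with a rate, for every $\kappa$ and on every bounded time interval. The resistance matrix is not approximated, so lubrication and all many-body effects are included. The initial positions may be independent, up to a conditioning that excludes near contact.
\item[(2)] The correction by $A_\rho^{-1}$ is the idea of \cite{HLW}. Here $A_\rho$ is the Brinkman friction operator, and we apply the correction at the particle level, inside the relative entropy method of Yau \cite{Yau} and Jabin and Wang \cite{JW}. It cancels the singular term only approximately. The defect is estimated variationally, with truncated Stokes flows as in \cite{All,DGR} and smeared charges as in \cite{Ser}. No estimate on the derivatives of $\cR$ is needed.
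\item[(3)] Neither $\cR$ nor $M$ is uniformly bounded: $\cR$ blows up at contact, and a dense cluster has a large mobility. Freezing the positions as in \cite{HLW} therefore gives no uniform mixing rate. Our averaging lemma needs only that the diagonal blocks of $M$ are bounded. This is why $\epsilon$ and $N$ can be unrelated.
\item[(4)] The entropy controls neither the steric stress nor the Coulomb energy of the configuration. We bound both by a modulated version of the interaction virial functional, which is known from hard-sphere dynamics \cite{Ill} and dispersive equations \cite{CKSTT}. This replaces the control of the minimal distance.
\end{description}

Section \ref{sec:main} contains the notation, the hypotheses and the main results, Theorems \ref{thm:main} and \ref{thm:BD}. In Section \ref{sec:corr} we construct the correction and estimate its defect. In Section \ref{sec:SK} we prove the averaging lemma, the virial estimate and the theorems. The appendices collect estimates on the resistance matrix, on fluctuations and on the limit equation. Constants $C$ depend only on $T,\kappa,F,W,\rho_0$, where $W$ is the profile of $U$. Any further dependence is shown by a subscript.

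\section{Preliminaries and main results}\label{sec:main}

Write $x_{ij}=x_i-x_j$, $s_{ij}=|x_{ij}|/a-2$ and $B_i=\overline B(x_i,a)$, and set
\[
\cX=\{X\in\R^{3N}:s_{ij}>0\text{ for all }i\ne j\},\qquad U(X)=\sum_{i<j}W(s_{ij}).
\]
Let $\bH$ be the Hilbert space of divergence-free fields $\varphi\in L^6(\R^3)$ with norm $\|\nabla\varphi\|_2$. We say that $\varphi\in\bH$ \emph{extends} $V\in\R^{6N}$ if
\[
\varphi(x)=v_i+\sqrt{5/2}\;a^{-1}\omega_i\times(x-x_i)\quad\text{on }B_i\text{ for every }i .
\]
With this normalization of $\omega_i$, the kinetic energy of homogeneous spheres is $\epsilon|V|^2/2$. The fluid velocity $u[X,V]$ is the extension of least norm. It solves the Stokes equations outside the spheres with no-slip conditions. The resistance matrix, in units of the drag $6\pi a=\kappa/N$ of one sphere, is the symmetric matrix defined by
\[
V\cdot\cR(X)V=\frac N\kappa\,\|\nabla u[X,V]\|_2^2 .
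\]
A minimizer is orthogonal to the extensions of $0$. Hence
\begin{equation}\label{eq:orth}
V'\cdot\cR V=\frac N\kappa\int\nabla\varphi:\nabla u[X,V]\quad\text{whenever $\varphi$ extends }V'.
\end{equation}
We write $|V|_\cR^2=V\cdot\cR V$ and $|G|_M^2=G\cdot MG$, so that $|G\cdot V|\le|G|_M|V|_\cR$.

Vectors and matrices on $\R^{3N}$ are extended to $\R^{6N}$ by zero angular components. This applies in particular to derivatives in $X$, which are denoted by $\nabla$. For a field $h$ on $\R^3$, the bold letter $\mathbf h$ stands for $(h(x_i))_{i\le N}$. For $S\subset\{1,\dots,N\}$, $\mathbf h^S$ keeps only the components with $i\in S$. For a kernel $q$ and a scalar or vector measure $\mathfrak m$, we put $q[\mathfrak m]=\iint q(x-y)\,\mathfrak m(\mathrm{d}x)\cdot\mathfrak m(\mathrm{d}y)$.

Our hypotheses are the following.
\begin{description}
\item[(A1)] $F\in C_b^\infty(\R^3;\R^3)$, and $\rho_0$ is a positive probability density with $\nabla\log\rho_0\in C_b^\infty$.
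\item[(A2)] $W\in C^\infty(0,\infty)$ is nonincreasing, vanishes on $[1,\infty)$, and satisfies $s^{-3}\le C(1+W(s))$ on $(0,1]$.
\end{description}
Let $(\rho,u)$ be the global smooth solution of \eqref{eq:limit} with datum $\rho_0$ given by Lemma \ref{lem:PDE}. Set $Y=\se\,V$, let $f_t$ be the law of $(X_t,Y_t)$, and let $\gamma$ be the standard Gaussian density on $\R^6$. With $\Ent(f|g)=\int f\log(f/g)$, define
\[
H(t)=\frac1N\Ent\big(f_t\,|\,(\rho_t\otimes\gamma)^{\otimes N}\big)+\frac1N\E\,U(X_t),\qquad \fe=\se+N^{-1/2}.
\]
The initial datum is always independent of the noise.

\begin{theorem}\label{thm:main}
Assume \textup{\textbf{(A1)}--\textbf{(A2)}} and let $T,\kappa>0$. There are $C,N_0,\epsilon_0>0$ such that the following holds for all $N\ge N_0$, all $0<\epsilon\le\epsilon_0$, and all initial laws on $\cX\times\R^{6N}$ with $H(0)<\infty$. Equation \eqref{eq:SDE} has a unique global solution, and
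\begin{equation}\label{eq:mainH}
\sup_{t\le T}H(t)\le C\big(H(0)+\se+N^{-1/2}\big).
\end{equation}
Moreover, for every ball $K\subset\R^3$ the mean fluid velocity $\bar u_t=\E\big[u[X_t,V_t]\,\big|\,X_t\big]$ satisfies
\begin{equation}\label{eq:mainu}
\int_0^T\E\|\bar u_t-u_t\|_{L^2(K)}^2\dd t\le C_K\big(H(0)+\se+N^{-1/2}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:BD}
Assume \textup{\textbf{(A1)}--\textbf{(A2)}}, and let $C,N_0$ be as above and $N\ge N_0$. For the solution of \eqref{eq:BD}, set
\[
H^0(t)=\frac1N\Ent\big(\mathrm{Law}(X_t)\,|\,\rho_t^{\otimes N}\big)+\frac1N\E\,U(X_t).
\]
If $H^0(0)<\infty$, then the solution stays in $\cX$ for all times, and
\[
\sup_{t\le T}H^0(t)\le C\big(H^0(0)+N^{-1/2}\big).
\]
\end{theorem}

\begin{remark}
Let $f_0$ be $(\rho_0\otimes\gamma)^{\otimes N}$ conditioned on $\min_{i\ne j}|x_{ij}|\ge3a$. This event has probability at least $(1-CNa^3)^N$, and $U=0$ on it. So $H(0)\le CN^{-2}$. For this law, and for any exchangeable $f_0$, superadditivity of the entropy and Pinsker's inequality bound the $k$-particle marginals by
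\[
\big\|f_t^{(k)}-(\rho_t\otimes\gamma)^{\otimes k}\big\|_{L^1}^2\le4kH(t).
\]
\end{remark}

\begin{remark}
The proof uses the steric repulsion in \textup{\textbf{(A2)}} and does not cover $W=0$. It also does not cover $\kappa\to\infty$. We do not claim that the exponents in $\fe$ are optimal.
\end{remark}

\section{The global correction and the entropy inequality}\label{sec:corr}

In Section \ref{ssec:field} we introduce the correction. In Section \ref{ssec:entropy} we insert it into the entropy inequality, and in Section \ref{ssec:defect} we estimate its defect. From now on $N$ is large, $\epsilon$ is small, $t\le T$, and
\[
\mu=\frac1N\sum_i\delta_{x_i},\qquad\nu=\mu-\rho_t,\qquad\cV=\sum_{i<j}|W'(s_{ij})|,\qquad \cJ(t)=H(0)+\fe+\int_0^tH\dd s .
\]
Time arguments are often omitted.

\subsection{The global correction field}\label{ssec:field}

Let $\Phi$ be the Oseen tensor and $T_\rho h=\kappa\Phi*(\rho h)$. The operator $T_\rho$ is bounded, self-adjoint and nonnegative on $L^2(\rho)$. A cloud of density $\rho$ moving with velocity $h$ creates the fluid velocity $P_\rho h$ that solves Brinkman's equation $P_\rho h=T_\rho(h-P_\rho h)$. The cloud then feels the friction $A_\rho h=h-P_\rho h$. Thus $P_\rho=T_\rho(I+T_\rho)^{-1}$ is a strict contraction, and
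\[
A_\rho^{-1}=\sum_{n\ge0}P_\rho^n=I+T_\rho .
\]
Since $\Phi*\nabla\rho=0$, the fields
\[
\xi:=F-\nabla\log\rho,\qquad b:=A_\rho^{-1}\xi
\]
satisfy $b=\xi+u$. In terms of them, \eqref{eq:limit} reads
\begin{equation}\label{eq:limit2}
\partial_t\log\rho+b\cdot\nabla\log\rho+\dv b=0,\qquad\int\nabla u:\nabla\varphi=\kappa\int\rho\,\xi\cdot\varphi\quad(\varphi\in\bH).
\end{equation}

For a $C^1$ field $\Psi(t,X)\in\R^{6N}$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\begin{aligned}
\mathrm{d}(\se\,\Psi\cdot Y)={}&\big[\se\,\partial_t\Psi\cdot Y+Y\cdot\nabla\Psi\,Y+\Psi\cdot(\bF-\nabla U)-\Psi\cdot\cR V\big]\mathrm{d}t\\
&+\sqrt2\,\Psi\cdot\cR^{1/2}\dd\mathbb B .
\end{aligned}
\end{equation}
The derivative of $NH$ contains the term $\bx\cdot V$, which is of order $\epsilon^{-1/2}$. The choice $\Psi=M\bx$ would cancel it exactly, but we have no uniform bound on $\nabla M$. We take $\Psi=\bb$ instead. This leaves the defect $\bx-\cR\bb$, the quadratic remainder $Y\cdot\nabla\bb\,Y$, and the steric term $\bb\cdot\nabla U$.

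\subsection{Moment estimates and the corrected entropy inequality}\label{ssec:entropy}

Let $\Psi^0_i=N^{-1}\sum_{j\ne i}x_{ij}/|x_{ij}|$. The map $x\mapsto x/|x|$ is monotone, so
\begin{equation}\label{eq:mono}
(\Psi^0_i-\Psi^0_j)\cdot\frac{x_{ij}}{|x_{ij}|}\ge\frac2N .
\end{equation}
For any $\Psi$ we have
\begin{equation}\label{eq:virial}
-\Psi\cdot\nabla U=\frac1a\sum_{i<j}|W'(s_{ij})|\,(\Psi_i-\Psi_j)\cdot\frac{x_{ij}}{|x_{ij}|},
\end{equation}
and only pairs with $|x_{ij}|<3a$ contribute. In particular $|\bb\cdot\nabla U|\le C\cV$.

\begin{lemma}\label{lem:moments}
If $H(0)<\infty$, then \eqref{eq:SDE} has a unique global solution in $\cX\times\R^{6N}$, and
\[
\sup_{t\le T}\E\big(|Y|^2+U\big)+\E\int_0^T\big(|Y|_\cR^2+\cV\big)\dd t<\infty .
\]
\end{lemma}

\begin{proof}
The coefficients are smooth by Lemma \ref{lem:R}. Let $\mathsf L$ be the generator of $(X,Y)$ and $\mathsf E=1+|Y|^2/2+U$. Then $\E\,\mathsf E(0)<\infty$ by Lemma \ref{lem:fluct}(e). Since $\tr\cR\le C(N+U)$,
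\[
\mathsf L\mathsf E+\epsilon^{-1}|Y|_\cR^2=\epsilon^{-1}\tr\cR+\bF\cdot V\le C_{N,\epsilon}\,\mathsf E .
\]
The sublevel sets of $\mathsf E+|X|$ are compact in $\cX\times\R^{6N}$, and $X$ stays bounded while $\mathsf E$ does. Stopping and Gronwall's lemma give global existence and the bounds on $\mathsf E$ and $|Y|_\cR^2$. Now use \eqref{eq:ito} with $\Psi^0$. For fixed $N$, both $\Psi^0$ and $\nabla\Psi^0$ are bounded, so all terms except $\Psi^0\cdot\nabla U$ are integrable. By \eqref{eq:mono} and \eqref{eq:virial}, $-\Psi^0\cdot\nabla U\ge2\cV/(aN)$, which gives the bound on $\cV$.
\end{proof}

By H\"ormander's theorem, $f$ has a smooth density for $t>0$. On $\{f>0\}$ define
\[
w=\epsilon^{-1/2}\big(\nabla_Y\log f+Y\big),\qquad z=w-\bb,\qquad\bar Y=Y-\se\,\bb .
\]

\begin{lemma}\label{lem:entropy}
For $t\le T$,
\begin{equation}\label{eq:entropy}
NH(t)+\int_0^t\E|w|_\cR^2\dd s\le NH(0)+\int_0^t\E\,\mathfrak a\dd s,\qquad\mathfrak a:=\bx\cdot V-\sum_i\partial_t\log\rho(x_i).
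\end{equation}
In particular $H$ is bounded on $[0,T]$. For almost every $t$,
\begin{equation}\label{eq:ibp}
\E[w\,|\,X]=\E[V\,|\,X],\qquad\E[\bar Y\otimes\bar Y\,|\,X]=I+\se\,\E[\bar Y\otimes z\,|\,X].
\end{equation}
\end{lemma}

\begin{proof}
Put $\bar f=(\rho\otimes\gamma)^{\otimes N}e^{-U}$ and $h=f/\bar f$, so that $NH=\int\bar f\,h\log h$. The adjoint of $\mathsf L$ is
\[
\mathsf L^*g=-\mathcal Tg+\epsilon^{-1}\dv_Y\big(\bar f\,\cR\nabla_Y(g/\bar f)\big),\qquad\mathcal T=\epsilon^{-1/2}\big(Y\cdot\nabla+(\bF-\nabla U)\cdot\nabla_Y\big),
\]
and $(\partial_t+\mathcal T)\bar f=-\mathfrak a\bar f$. Take smooth $\chi_n\uparrow1$ with compact support in $(0,\infty)$ and $\chi_n\ge0$. Define $\beta_n$ by $\beta_n''(s)=\chi_n(s)/s$, $\beta_n'(1)=1$, $\beta_n(0)=0$. Then
\[
-1\le\beta_n(s)\le C(1+s\log_+s),\qquad|\beta_n(s)|\le C_ns,\qquad s\beta_n'-\beta_n=\int_0^s\chi_n ,
\]
and $\beta_n(s)\to s\log s$. The chain rule shows that $g=\beta_n(h)\bar f$ solves
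\[
\partial_tg=\mathsf L^*g+\mathfrak a\bar f\int_0^h\chi_n-\chi_n(h)\,|w|_\cR^2f .
\]
Integrate this over $[t_0,t]$ against $\vartheta_k=\vartheta\big((\mathsf E+\sqrt{1+|X|^2})/k\big)$, where $\vartheta$ is a smooth nonincreasing cutoff equal to $1$ near $0$. By Lemma \ref{lem:moments}, $\E\int_0^T|\mathsf L\vartheta_k|\dd s\le C_{N,\epsilon,f_0}/k$. Since $|g|\le C_nf$, the term with $\mathsf L^*$ vanishes as $k\to\infty$.

Next let $t_0\to0$. On compact sets the stochastic flow tends to the identity in $C^1$, so $f_{t_0}\to f_0$ in $L^1$. Also $(f,\bar f)\mapsto\beta_n(f/\bar f)\bar f$ is Lipschitz, so $g_{t_0}\to g_0$ in $L^1$. Finally let $n\to\infty$, using Fatou's lemma on the left of \eqref{eq:entropy} and dominated convergence on the right.

Lemma \ref{lem:R} gives $|w|^2\le CN|w|_\cR^2$, so $\E|w|^2<\infty$ for almost every $t$. Then \eqref{eq:ibp} follows by integrating $\se\,fz=\nabla_Yf+\bar Yf$ in $Y$ against $1$ and $\bar Y$.
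\end{proof}

\begin{lemma}\label{lem:identity}
Let $\Psi$ be $C^1$, with $\nabla\Psi$ bounded and $|\Psi_i|+|\partial_t\Psi_i|\le C$. Then
\begin{equation}\label{eq:identity}
\int_0^t\E\big[Y\cdot\nabla\Psi\,Y+\Psi\cdot(\bF-\nabla U)-\Psi\cdot\cR w\big]\dd s=\cB_t(\Psi),
\end{equation}
where $|\cB_t(\Psi)|\le\eta NH(t)+C_\eta N\cJ(t)$ for every $\eta\in(0,1]$.
\end{lemma}

\begin{proof}
Take expectations in \eqref{eq:ito}, which Lemma \ref{lem:moments} allows, and use \eqref{eq:ibp}. This gives \eqref{eq:identity} with
\[
\cB_t(\Psi)=\se\,\E[\Psi\cdot Y]\Big|_0^t-\se\int_0^t\E\,\partial_s\Psi\cdot Y\dd s .
\]
By Lemma \ref{lem:fluct}(d), $\se\,|\E\,G\cdot Y|\le\eta NH+C\epsilon N/\eta$ for $G=\Psi$ and $G=\partial_t\Psi$.
\end{proof}

\begin{proposition}\label{prop:corrected}
For $t\le T$,
\begin{equation}\label{eq:corrected}
\begin{aligned}
NH(t)+\int_0^t\E|z|_\cR^2\dd s\le{}&NH(0)+\cB_t(\bb)\\
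&+\int_0^t\E\big[(\bx-\cR\bb)\cdot z+\bb\cdot\nabla U+\tr\nabla\bb-Y\cdot\nabla\bb\,Y\big]\dd s .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Since $|\bb|_\cR^2\le C(N+U)$, all terms are finite. In \eqref{eq:entropy} replace $\E\,\bx\cdot V$ by $\E\,\bx\cdot w$, and write
\[
-|w|_\cR^2+\bx\cdot w=-|z|_\cR^2+(\bx-\cR\bb)\cdot z+\bx\cdot\bb-\bb\cdot\cR w .
\]
Eliminate $\bb\cdot\cR w$ by \eqref{eq:identity}. It remains to note that $(\bx-\bF)\cdot\bb-\sum_i\partial_t\log\rho(x_i)=\tr\nabla\bb$, by \eqref{eq:limit2}.
\end{proof}

\subsection{The defect of the correction}\label{ssec:defect}

Set $\ell=\sqrt{\fe}\le1$ and split the Coulomb kernel as
\[
\frac1{|x|}=g_\ell(x)+k_\ell(x),\qquad k_\ell(x)=\frac{e^{-|x|/\ell}}{|x|} .
\]
Then $0\le g_\ell\le\min(1/\ell,1/|x|)$ and $\|k_\ell\|_{L^1}=4\pi\fe$. The kernel $g_\ell$ is positive definite, because its Fourier transform is $4\pi\big(|p|^{-2}-(|p|^2+\ell^{-2})^{-1}\big)$.

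Particles in very dense clusters have to be treated separately. Fix $\lambda\in(0,1]$, to be chosen later, and put $L=\lambda/\epsilon$. As $\ell\ge\epsilon^{1/4}$, we may take $\epsilon$ so small that $L\ge1/\ell$. Constants $C$ will not depend on $\lambda$.

Start from $c_{ij}=0$ and go through the pairs $i<j$ in lexicographic order. Give $c_{ij}=c_{ji}$ the largest value in $[0,k_\ell(x_{ij})/N]$ that keeps all row sums at most $L$. Let
\[
S=\Big\{i:\sum_jc_{ij}=L\Big\},\qquad\Gamma=\sum_{i\ne j}c_{ij}.
\]
These are measurable functions of $X$. If $c_{ij}<k_\ell(x_{ij})/N$, then $i\in S$ or $j\in S$. Therefore
\begin{equation}\label{eq:greedy}
\frac1N\sum_{i,j\notin S,\ i\ne j}k_\ell(x_{ij})\le\Gamma,\qquad|S|\le\Gamma/L\le\ell\,\Gamma .
\end{equation}
Define
\[
\cE=Ng_\ell[\nu]+\Gamma+\cV\ge0,\qquad\bd=\bx-\bx^S-\cR\bb .
\]

\begin{proposition}\label{prop:defect}
For every ball $K$,
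\begin{align}
\E|\bd|_M^2&\le C\,\E\,\cE+CN(H+\fe),\label{eq:defect}\\
N\,\E\|u[X,\bb]-u\|_{L^2(K)}^2&\le C_K\big(\E\,\cE+N(H+\fe)\big).\label{eq:defectu}
\end{align}
\end{proposition}

\begin{proof}
Let $r=N^{-1/2}\ge4a$. Let $\cN$ be the set of $i$ such that $|x_{ij}|\le2r$ for some $j\ne i$, and let $\cI$ be the complement of $\cN\cup S$. Write $\xi_i=\xi(x_i)$ and
\[
\cG=Ng_\ell[\xi\nu]+\Gamma+|\cN|+U+N\fe .
\]
We first show that $|\bd|_M^2\le C\cG$ and $N\|u[X,\bb]-u\|^2_{L^2(K)}\le C_K\cG$ for every $X\in\cX$.

\smallskip\noindent\textbf{Step 1: An extension of $\bb$.}
For $i\in\cI$, let $\zeta_i$ be the truncated Stokes flow of Lemma \ref{lem:stokeslet} with centre $x_i$ and velocity $\xi_i$, and let $\theta_i$ be the associated force. For every $i$, let $e_i$ be the extension given by Lemma \ref{lem:ext} of the field $u(x_i)-u+\mathbf 1_{\{i\notin\cI\}}\xi_i$. With $e=\sum_ie_i$, the field
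\[
\tilde b=u+\sum_{i\in\cI}\zeta_i+e
\]
equals $b(x_i)$ on $B_i$, so it extends $\bb$. Lemma \ref{lem:ext} and \eqref{eq:greedy} give
\begin{equation}\label{eq:e}
\|\nabla e\|_2^2\le Ca\big(Na^2+|S|+|\cN|+U\big)\le C\cG/N .
\end{equation}

Put $r_i=r$ for $i\in\cI$ and $r_i=a$ otherwise. The balls $B(x_i,r_i)$ are disjoint. Let $\sigma_i$ be the uniform probability measure on $\partial B(x_i,r_i)$, and set
\[
\mathfrak m=\frac1N\sum_{i\notin S}\xi_i\sigma_i-\rho\xi .
\]
If $\varphi$ extends some $V'=(v_i',\omega_i')_i$, its average over $\partial B_i$ is $v_i'$. So \eqref{eq:limit2} and Lemma \ref{lem:stokeslet} yield
\begin{equation}\label{eq:residual}
\frac\kappa N(\bx-\bx^S)\cdot V'-\int\nabla\tilde b:\nabla\varphi=\kappa\langle\mathfrak m,\varphi\rangle+\frac\kappa N\sum_{i\in\cI}\langle\theta_i-\xi_i\sigma_i,\varphi\rangle-\int\nabla e:\nabla\varphi .
\end{equation}
The measure $\theta_i-\xi_i\sigma_i$ has total mass zero. By the Poincar\'e and trace inequalities and scaling, its pairing with $\varphi$ is at most $Cr^{-1/2}\|\nabla\varphi\|_{L^2(B(x_i,r))}$. The middle term in \eqref{eq:residual} is therefore at most $C(Nr)^{-1/2}\|\nabla\varphi\|_2\le C\sqrt\fe\,\|\nabla\varphi\|_2$.

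\smallskip\noindent\textbf{Step 2: The energy of $\mathfrak m$.}
We have $4\pi\|\mathfrak m\|_{\dot H^{-1}}^2=|\cdot|^{-1}[\mathfrak m]$. By Newton's theorem, two different measures $\sigma_i,\sigma_j$ interact as point masses, and $\sigma_i$ has self-energy $1/r_i$. The Newtonian potential of $\rho\xi$ is Lipschitz. Hence, with $\nu'=N^{-1}\sum_{i\notin S}\delta_{x_i}-\rho$,
\[
4\pi\|\mathfrak m\|_{\dot H^{-1}}^2\le\iint_{x\ne y}\frac{\xi(x)\cdot\xi(y)}{|x-y|}\,\nu'(\mathrm{d}x)\nu'(\mathrm{d}y)+C\Big(\frac1{Nr}+\frac{|\cN|}{N^2a}+r\Big).
\]
Split the kernel. By \eqref{eq:greedy}, the part with $k_\ell$ is at most $C(\Gamma/N+\fe)$. In the part with $g_\ell$ we restore the diagonal, which is nonnegative. Positive definiteness and \eqref{eq:greedy} then give
\[
g_\ell[\xi\nu']\le2g_\ell[\xi\nu]+\frac{C|S|^2}{N^2\ell}\le2g_\ell[\xi\nu]+\frac{C\Gamma}N .
\]
Thus $\|\mathfrak m\|_{\dot H^{-1}}^2\le C\cG/N$, and \eqref{eq:residual} is bounded in absolute value by $C(\cG/N)^{1/2}\|\nabla\varphi\|_2$.

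Take $\varphi=u[X,V']$. By \eqref{eq:orth} we get $|\bd\cdot V'|\le C\cG^{1/2}|V'|_\cR$ for all $V'$, that is, $|\bd|_M^2\le C\cG$. Next take $\varphi=\tilde b-u[X,\bb]$, which extends $0$. Then $\|\nabla\varphi\|_2^2=\int\nabla\tilde b:\nabla\varphi$, so $\|\nabla\varphi\|_2^2\le C\cG/N$. Together with \eqref{eq:e}, Sobolev's inequality and $\|\sum_i\zeta_i\|_2^2\le CNa^2r$, this gives the bound on $u[X,\bb]-u$.

\smallskip\noindent\textbf{Step 3: The expectation of $\cG$.}
Let $m=1+\sup|\xi|$ and $\hat\xi=\big(\xi,\sqrt{m^2-|\xi|^2}\big)$. This is a Lipschitz field of constant length $m$. Positive definiteness gives
\[
g_\ell[\xi\nu]\le g_\ell[\hat\xi\nu]=m^2g_\ell[\nu]-\frac12\iint g_\ell(x-y)\,|\hat\xi(x)-\hat\xi(y)|^2\,\nu(\mathrm{d}x)\nu(\mathrm{d}y).
\]
The last kernel is bounded uniformly in $\ell$. By Lemma \ref{lem:fluct}(a),(c) and $\E\,U\le NH$, we conclude that $\E\,\cG\le C\,\E\,\cE+CN(H+\fe)$.
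\end{proof}

\section{Smoluchowski--Kramers approximation}\label{sec:SK}

In Section \ref{ssec:avg} we average quadratic functions of the velocity. In Section \ref{ssec:virial} we use this to bound $\cE$ by a small fraction of the entropy dissipation. The theorems are proved in Section \ref{ssec:proof}.

\subsection{The averaging lemma}\label{ssec:avg}

By Lemma \ref{lem:fluct}(e),
\begin{equation}\label{eq:Y2}
\E|Y|^2+\E|\bar Y|^2\le CN(1+H).
\end{equation}

\begin{lemma}\label{lem:avg}
For almost every $t$, the following holds for every $\eta>0$ and every bounded measurable field $A(X)$ of $6N\times6N$ matrices.
\begin{enumerate}
\item[(i)] If $A$ is symmetric and nonnegative, then
\[
\E\tr A\le\E\,\bar Y\cdot A\bar Y+\eta\,\E|z|_\cR^2+\frac\epsilon{4\eta}\,\E\tr(AMA).
\]
\item[(ii)] If $\|A\|\le m$ in operator norm, then
\[
\big|\E(Y\cdot AY-\tr A)\big|\le\eta\,\E|z|_\cR^2+C_{\eta,m}N(H+\fe).
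\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $Q=\frac\epsilon{4\eta}A^{1/2}MA^{1/2}$ and $\tilde A=A^{1/2}(I+Q)^{-1}A^{1/2}$. By \eqref{eq:ibp} and Young's inequality,
\[
\E\tr\tilde A=\E\big[\bar Y\cdot\tilde A\bar Y-\se\,\tilde A\bar Y\cdot z\big]\le\E\,\bar Y\cdot\Big(\tilde A+\frac\epsilon{4\eta}\tilde AM\tilde A\Big)\bar Y+\eta\,\E|z|_\cR^2 .
\]
The matrix in parentheses equals $A^{1/2}(I+2Q)(I+Q)^{-2}A^{1/2}$, which is at most $A$. On the other hand, $(I+Q)^{-1}\ge I-Q$ gives $\tr\tilde A\ge\tr A-\frac\epsilon{4\eta}\tr(AMA)$.

(ii) We may assume that $A$ is symmetric and $m=1$. Let $P$ be the spectral projection of $M$ on $(\epsilon^{-1/2},\infty)$. By Lemma \ref{lem:R}, $\tr P\le\se\tr M\le C\se N$. Lemma \ref{lem:fluct}(e) then gives $\E|P\bar Y|^2\le CN(H+\se)$. By \eqref{eq:ibp},
\[
\E|(I-P)\bar Y|^2\le6N+\se\,\E\,(I-P)\bar Y\cdot z\le6N+\eta\,\E|z|_\cR^2+\frac{\se}{4\eta}\,\E|\bar Y|^2 .
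\]
With \eqref{eq:Y2}, we obtain $\E|\bar Y|^2-6N\le\eta\,\E|z|_\cR^2+C_\eta N(H+\fe)$. Now apply (i) to $I\pm A$. The trace in the last term of (i) is then at most $4\tr M\le CN$, so
\[
\pm\E(\tr A-\bar Y\cdot A\bar Y)\le2\eta\,\E|z|_\cR^2+C_\eta N(H+\fe).
\]
Replacing $\bar Y$ by $Y$ costs at most $C\se N(1+H)$. Renaming $\eta$ finishes the proof.
\end{proof}

For symmetric weights $p_{ij}\ge0$, let $A[p]$ be the nonnegative symmetric matrix with
\[
V\cdot A[p]V=\sum_{i<j}p_{ij}\,|\Pi(x_{ij})(v_i-v_j)|^2,\qquad\Pi(x)=I-\frac{x\otimes x}{|x|^2}.
\]
In a column of $A[p]$ that belongs to particle $i$, the lengths of the $N$ blocks add up to at most $2\sum_jp_{ij}$. Since $|G|_M\le C\sum_j|G_j|$ by Lemma \ref{lem:R}, we have
\begin{equation}\label{eq:graph}
\tr A[p]=2\sum_{i\ne j}p_{ij},\qquad\tr\big(A[p]MA[p]\big)\le C\sum_i\Big(\sum_jp_{ij}\Big)^2 .
\end{equation}

\subsection{The virial estimate}\label{ssec:virial}

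\begin{proposition}\label{prop:virial}
For every $\eta\in(0,1]$ there is $\lambda\in(0,1]$ such that, for $N$ large and $\epsilon$ small,
\[
\int_0^t\E\,\cE\dd s\le\eta\Big(NH(t)+\int_0^t\E|z|_\cR^2\dd s\Big)+C_\eta N\cJ(t),\qquad t\le T .
\]
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1]$ with $40\kappa\delta^2\sup\rho\le1$. Put $\Lambda=\kappa^2/\delta^2$ and $\psi(x)=-\delta e^{-|x|/\delta}$. Then
\begin{equation}\label{eq:psi}
\nabla\psi=e^{-|x|/\delta}\frac x{|x|},\qquad\nabla^2\psi=e^{-|x|/\delta}\Big(\frac{\Pi(x)}{|x|}-\frac{x\otimes x}{\delta|x|^2}\Big),
\end{equation}
and we set $\nabla\psi(0)=0$. We shall apply Lemma \ref{lem:identity} to
\[
\Psi=\Psi^1+\Lambda D\,\Psi^0,\qquad\Psi^1_i=(\nabla\psi*\nu)(x_i),\qquad D=e^{-|\cdot|/\delta}[\nu].
\]
The kernel of $D$ is positive definite, so $0\le D\le4$ and $|e^{-|\cdot|/\delta}*\nu|\le\sqrt D$. Moreover $|\nabla_{x_i}D|\le C/N$. By Lemma \ref{lem:PDE}, $\Psi$ satisfies the hypotheses of Lemma \ref{lem:identity}. Lemma \ref{lem:R} and Lemma \ref{lem:fluct}(a),(b) give
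\begin{equation}\label{eq:Psismall}
\E D\le C(H+\fe),\qquad\E|\Psi|_\cR^2\le C\,\E\big(|\Psi|^2+U\big)\le CN(H+\fe).
\end{equation}
Since $\cR w-\bx=\cR z-\bd-\bx^S$, identity \eqref{eq:identity} can be written as
\begin{equation}\label{eq:mor}
\begin{aligned}
&\int_0^t\E\big[-\Psi\cdot\nabla U+Y\cdot\nabla\Psi\,Y+\Psi\cdot(\bF-\bx)\big]\dd s\\
&\qquad=\int_0^t\E\big[\Psi\cdot\cR z-\Psi\cdot\bd-\Psi\cdot\bx^S\big]\dd s+\cB_t(\Psi).
\end{aligned}
\end{equation}

\smallskip\noindent\textbf{Step 1: The steric term.}
Let $|x_{ij}|<3a$ and $n=x_{ij}/|x_{ij}|$. No other centre lies on the segment from $x_j$ to $x_i$. We integrate along this segment, using
\[
\nabla^2\psi\ge-\delta^{-1}e^{-|x|/\delta}I,\qquad\|\nabla^2\psi\|_{L^1}\le12\pi\delta^2,\qquad e^{-|\cdot|/\delta}*\mu\le8\pi\delta^3\sup\rho+\sqrt D .
\]
The result is
\[
(\Psi^1_i-\Psi^1_j)\cdot n\ge\frac2Ne^{-3a/\delta}-3a\Big(20\pi\delta^2\sup\rho+\frac{\sqrt D}\delta\Big).
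\]
Recall that $3aN=\kappa/(2\pi)$, and note that $\kappa\sqrt D/\delta\le\frac14+\Lambda D$. For large $N$ the right side is thus at least $N^{-1}(\frac32-\frac14-\frac14-\Lambda D)$. By \eqref{eq:mono} we get $(\Psi_i-\Psi_j)\cdot n\ge1/N$, and \eqref{eq:virial} gives
\begin{equation}\label{eq:step1}
-\Psi\cdot\nabla U\ge\frac{6\pi}\kappa\,\cV .
\end{equation}

\smallskip\noindent\textbf{Step 2: The kinetic term.}
Let $A^0=\nabla\Psi^0$, which is $A[p]$ with $p_{ij}=1/(N|x_{ij}|)$. Then
\[
\nabla\Psi=(1+\Lambda D)A^0+A',\qquad A'=(\nabla\Psi^1-A^0)+\Lambda\,\Psi^0\otimes\nabla D .
\]
By \eqref{eq:psi}, $\nabla^2\psi-\Pi/|x|$ is bounded, and so is $\nabla^2\psi*\rho$. The rank-one term has bounded norm and trace. Hence $\|A'\|\le C$.

Let $A^\ell$ be $A[p]$ with $p_{ij}=g_\ell(x_{ij})/N$. Then $A^0\ge A^\ell+A[c]$. As $b$ is Lipschitz, $|(A^0\bb)_i|\le C$ for all $i$. Therefore
\[
Y\cdot\nabla\Psi\,Y\ge\bar Y\cdot A^\ell\bar Y+\bar Y\cdot A[c]\bar Y+Y\cdot A'Y-C\sqrt{\epsilon N}\,|\bar Y| .
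\]
We apply Lemma \ref{lem:avg}(i) to $A^\ell$ and $A[c]$, and Lemma \ref{lem:avg}(ii) to $A'$. By \eqref{eq:graph},
\[
\epsilon\tr(A^\ell MA^\ell)\le\frac{C\epsilon N}{\ell^2}\le CN\fe,\qquad\epsilon\tr\big(A[c]MA[c]\big)\le C\epsilon L\Gamma=C\lambda\Gamma,\qquad\tr A[c]=2\Gamma .
\]
Choose $\lambda$ so that $C\lambda\le4\eta$. With \eqref{eq:Y2}, we obtain
\begin{equation}\label{eq:step2}
\E\,Y\cdot\nabla\Psi\,Y\ge\E\big[\tr(A^\ell+\nabla\Psi^1-A^0)+\Gamma\big]-3\eta\,\E|z|_\cR^2-C_\eta N(H+\fe).
\end{equation}

\smallskip\noindent\textbf{Step 3: The modulated energy.}
The function $q_0=\Delta\psi-2/|x|$ is bounded. Put $q=2g_\ell+q_0$, so that $\Delta\psi=q+2k_\ell$. We have
\[
\frac1N\tr(A^\ell+\nabla\Psi^1-A^0)=\frac1{N^2}\sum_{i\ne j}q(x_{ij})-\int\Delta\psi*\rho\dd\mu=\int q*\nu\dd\mu+O(\fe),
\]
because $|q(0)|/N\le C/(N\ell)\le C\fe$ and $k_\ell*\rho\le C\fe$. Next, $F-\xi=\nabla\log\rho$ gives
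\[
\frac1N\Psi^1\cdot(\bF-\bx)=\int(\nabla\psi*\nu)\cdot\nabla\log\rho\dd\mu .
\]
If $\mu$ is replaced by $\rho$ in the two integrals against $\mu$, their sum becomes $-2\int(k_\ell*\rho)\dd\nu=O(\fe)$, by integration by parts. Subtracting this quantity, we find that the sum of the two left sides equals
\[
2g_\ell[\nu]+\iint\big[q_0(x-y)+\nabla\psi(x-y)\cdot\nabla\log\rho(x)\big]\nu(\mathrm{d}x)\nu(\mathrm{d}y)+O(\fe).
\]
The kernel in brackets is bounded, so Lemma \ref{lem:fluct}(a) applies. Also $|\Lambda D\Psi^0\cdot(\bF-\bx)|\le CND$. Combining this with \eqref{eq:Psismall}, \eqref{eq:step1} and \eqref{eq:step2}, we see that the expectation on the left of \eqref{eq:mor} is at least
\[
c_*\,\E\,\cE-3\eta\,\E|z|_\cR^2-C_\eta N(H+\fe),\qquad c_*=\min(1,6\pi/\kappa).
\]

\smallskip\noindent\textbf{Step 4: The right side of \eqref{eq:mor}.}
Young's inequality, \eqref{eq:defect} and \eqref{eq:Psismall} give
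\[
\E\big[\Psi\cdot\cR z-\Psi\cdot\bd\big]\le\eta\,\E|z|_\cR^2+\frac{c_*}4\E\,\cE+C_\eta N(H+\fe).
\]
By \eqref{eq:greedy}, $|\Psi\cdot\bx^S|\le C\ell\,\Gamma\le c_*\cE/4$ once $\fe$ is small. The integral $\int_0^t\E\,\cE\dd s$ is finite by Lemma \ref{lem:moments}, so these terms can be absorbed. Using the bound on $\cB_t(\Psi)$, we arrive at
\[
\frac{c_*}2\int_0^t\E\,\cE\dd s\le\eta NH(t)+4\eta\int_0^t\E|z|_\cR^2\dd s+C_\eta N\cJ(t).
\]
Replacing $\eta$ by $c_*\eta/8$ proves the proposition.
\end{proof}

\subsection{Proof of the main results}\label{ssec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We estimate the right side of \eqref{eq:corrected}, writing $\bx-\cR\bb=\bd+\bx^S$. First, $\bd\cdot z\le\frac14|z|_\cR^2+|\bd|_M^2$, and the last term is bounded by \eqref{eq:defect}. For the particles in $S$ we use the entropy in place of the dissipation. By \eqref{eq:ibp}, Lemma \ref{lem:fluct}(d) with $\alpha=1/\lambda$, and \eqref{eq:greedy},
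\[
\E\,\bx^S\cdot z=\E\big[\epsilon^{-1/2}\bx^S\cdot Y-\bx^S\cdot\bb\big]\le\frac{NH}\lambda+C(L+1)\,\E|S|\le\frac{NH}\lambda+C\,\E\,\Gamma .
\]
Next, $|\bb\cdot\nabla U|\le C\cV$. The quadratic remainder is bounded by Lemma \ref{lem:avg}(ii), and $\cB_t(\bb)$ by Lemma \ref{lem:identity}, both with $\eta=\frac14$. Altogether,
\[
\frac34NH(t)+\frac12\int_0^t\E|z|_\cR^2\dd s\le C_1\int_0^t\E\,\cE\dd s+C_\lambda N\cJ(t),
\]
where $C_1\ge1$ does not depend on $\lambda$. Apply Proposition \ref{prop:virial} with $\eta=1/(4C_1)$. This fixes $\lambda$, $N_0$ and $\epsilon_0$, and gives
\[
\frac12NH(t)+\frac14\int_0^t\E|z|_\cR^2\dd s\le CN\cJ(t).
\]
Gronwall's lemma proves \eqref{eq:mainH}. Using Proposition \ref{prop:virial} once more, we also get
\begin{equation}\label{eq:diss}
\int_0^T\E\big(|z|_\cR^2+\cE\big)\dd t\le CN\big(H(0)+\fe\big).
\end{equation}
By linearity and \eqref{eq:ibp}, $\bar u-u[X,\bb]=u\big[X,\E[z|X]\big]$. Hence
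\[
\E\|\nabla(\bar u-u[X,\bb])\|_2^2\le\frac\kappa N\,\E|z|_\cR^2 .
\]
Now \eqref{eq:mainu} follows from Sobolev's inequality, \eqref{eq:defectu} and \eqref{eq:diss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BD}]
Here $N$ is fixed, so $M$ is bounded by Lemma \ref{lem:R}. The generator of \eqref{eq:BD} is
\[
\mathcal L\varphi=\dv(M_{\rm t}\nabla\varphi)+(\bF-\nabla U)\cdot M_{\rm t}\nabla\varphi .
\]

\smallskip\noindent\textbf{Step 1: No explosion.}
By Girsanov's theorem we may assume in this step that $F=\nabla\log\rho_0$. Then $\mathcal L$ is symmetric with respect to the finite measure $m=\rho_0^{\otimes N}e^{-U}\mathrm{d}X$. Choose $\chi_n\in C_c^\infty(\cX;[0,1])$ equal to $1$ where $|X|\le n$ and $\min s_{ij}\ge1/n$, with $|\nabla\chi_n|\le C_Nn$. We can require $|\nabla\chi_n|\le C_N/n$ where $\min s_{ij}\ge1/n$. By \textbf{(A2)}, $e^{-U}\le e^{1-n^3/C}$ on the remaining set. Thus
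\[
\int\big((1-\chi_n)^2+|\nabla\chi_n|_M^2\big)\dd m\to0 .
\]
Let $\mathcal O_n\Subset\cX$ be a smooth open set containing the support of $\chi_n$, with exit time $\tau_n$. The function $\varphi_n(X)=\E_Xe^{-\tau_n}$ minimizes $\int_{\mathcal O_n}(\varphi^2+|\nabla\varphi|_M^2)\dd m$ among functions with boundary value $1$. Comparison with $1-\chi_n$ shows that $\varphi_n\to0$ in $L^2(m)$. So the process does not leave $\cX$ from almost every starting point, and hence not from the given initial law.

\smallskip\noindent\textbf{Step 2: The limit $\epsilon\to0$.}
Let $(X^\epsilon,Y^\epsilon)$ solve \eqref{eq:SDE} with initial law $\mathrm{Law}(X_0)\otimes\gamma^{\otimes N}$, so that $H(0)=H^0(0)$. For $\varphi\in C_c^\infty([0,t]\times\cX)$, use \eqref{eq:ito} with the exact correction $\Psi=M\nabla\varphi$, for which $\Psi\cdot\cR V=\nabla\varphi\cdot V$. By \eqref{eq:ibp}, \eqref{eq:Y2} and \eqref{eq:diss}, the time integral of $\E(Y\cdot\nabla\Psi\,Y-\tr\nabla\Psi)$ is $O(\se)$. Therefore
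\begin{equation}\label{eq:weak}
\E\,\varphi(t,X^\epsilon_t)-\E\,\varphi(0,X_0)=\int_0^t\E\,(\partial_s+\mathcal L)\varphi(s,X_s^\epsilon)\dd s+O(\se).
\end{equation}
Let $0\le\phi\in C_c^\infty(\cX)$, and let $\mathcal O\Subset\cX$ be a smooth open set containing its support. Let $\tilde\varphi\ge0$ solve $(\partial_s+\mathcal L)\tilde\varphi=0$ in $\mathcal O$, with zero boundary values and $\tilde\varphi(t)=\phi$. Take a smooth convex $\beta$ on $[0,\infty)$ that vanishes near $0$ and satisfies $\beta(s)\le s$. Then $\varphi=\beta(\tilde\varphi)$ is admissible in \eqref{eq:weak}, and $(\partial_s+\mathcal L)\varphi\ge0$. Let $\epsilon\to0$, then $\beta(s)\uparrow s$, and then $\mathcal O\uparrow\cX$. By Step 1,
\[
\liminf_{\epsilon\to0}\E\,\phi(X_t^\epsilon)\ge\E\,\phi(X_t).
\]
By the portmanteau theorem, $X^\epsilon_t$ converges in law to $X_t$. Relative entropy decreases under taking marginals, and both terms of $H^0$ are lower semicontinuous. So $H^0(t)\le\liminf_{\epsilon\to0}H(t)$, and \eqref{eq:mainH} completes the proof.
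\end{proof}

\appendix

\section{Estimates of the resistance matrix}

Put $s_i=\min(1,\min_{j\ne i}s_{ij})$ and $U_i=\sum_{j\ne i}W(s_{ij})$. The balls $B(x_i,a+as_i/2)$ are disjoint. By \textbf{(A2)}, $s_i^{-3}\le C(1+U_i)$.

\begin{lemma}\label{lem:ext}
Let $\phi$ be divergence-free, with $|\phi|+a|\nabla\phi|+a^2|\nabla^2\phi|\le m$ on $B(x_i,2a)$. Then there is $e_i\in\bH$, supported in $B(x_i,a+as_i/2)$, with $e_i=\phi$ on $B_i$ and
\[
\|\nabla e_i\|_2^2\le Ca(1+U_i)m^2 .
\]
\end{lemma}

\begin{proof}
Take $x_i=0$. Then $\phi=\curl\mathcal A$ with $\mathcal A(x)=\int_0^1\tau\phi(\tau x)\dd\tau\times x$. Set $e_i=\curl(\chi\mathcal A)$, where the cutoff $\chi$ passes from $1$ to $0$ across a shell of width $as_i/2$ around $B_i$. We have $|\nabla e_i|\le Cm/a$ on $B_i$. On the shell, whose volume is at most $Ca^3s_i$, we have $|\nabla e_i|\le Cm/(as_i^2)$.
\end{proof}

\begin{lemma}\label{lem:R}
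The matrix $\cR$ is smooth and positive definite on $\cX$, and
\[
C^{-1}\max_i|V_i|^2\le|V|_\cR^2\le C\sum_i(1+U_i)|V_i|^2 .
\]
Consequently $|G|_M\le C\sum_i|G_i|$, $\tr M\le CN$ and $\tr\cR\le C(N+U)$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{lem:ext}. For the lower bound, scaling and Sobolev's inequality give
\[
a|V_i|^2\le C\|u[X,V]\|_{L^6(B_i)}^2\le C\|\nabla u[X,V]\|_2^2 .
\]
The bound on $|G|_M$ follows by duality, and the trace bounds follow by testing on basis vectors.

For smoothness, let $X$ be near $X^0$. Flows of compactly supported divergence-free fields provide volume-preserving diffeomorphisms $\Theta_X$ that are smooth in $X$ and translate a neighbourhood of each ball from $x_i^0$ to $x_i$. The map $\varphi\mapsto(\nabla\Theta_X)^{-1}\varphi\circ\Theta_X$ turns the definition of $\cR(X)$ into the minimization of a coercive quadratic form over a fixed affine subspace of $\bH$. This form depends smoothly on $X$, and hence so does its minimum.
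\end{proof}

\begin{lemma}\label{lem:stokeslet}
Let $r\ge4a$ and $\xi\in\R^3$. There are $\zeta\in\bH$ and a function $\theta$, both supported in $\overline B(0,r)$, such that $\zeta=\xi$ on $B(0,a)$,
\[
\|\zeta\|_2^2\le Ca^2r|\xi|^2,\qquad|\theta|\le Cr^{-3}|\xi|,\qquad\int\theta=\xi,
\]
and
\[
\int\nabla\zeta:\nabla\varphi=\frac\kappa N\langle\xi\sigma-\theta,\varphi\rangle\qquad\text{for all }\varphi\in\bH .
\]
Here $\sigma$ is the uniform probability measure on $\partial B(0,a)$.
\end{lemma}

\begin{proof}
For $|x|>a$ let
\[
\mathcal A=\Big(\frac{3a}{4|x|}-\frac{a^3}{4|x|^3}\Big)\xi\times x,\qquad p=\frac{3a\,\xi\cdot x}{2|x|^3},
\]
and for $|x|\le a$ let $\mathcal A=\xi\times x/2$ and $p=0$. Then $\curl\mathcal A$ is Stokes' flow around a translating sphere, whose surface traction is constant \cite{KK}. That is, $-\Delta\curl\mathcal A+\nabla p=6\pi a\,\xi\sigma$. Take a cutoff $\chi$ at scale $r$, equal to $1$ on $B(0,r/2)$, and set $\zeta=\curl(\chi\mathcal A)$. Then
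\[
-\Delta\zeta+\nabla(\chi p)=6\pi a(\xi\sigma-\theta),
\]
with $\theta$ supported in $r/2\le|x|\le r$. The bounds follow by differentiation. The left side has integral zero, so $\int\theta=\xi$.
\end{proof}

\section{Fluctuation estimates}

Part (a) below is a form of the large deviation estimate of Jabin and Wang \cite{JW}. Its martingale proof follows Lim, Lu and Nolen \cite{LLN}.

\begin{lemma}\label{lem:fluct}
Let $q$ be a measurable function on $\R^3\times\R^3$ with $|q|\le1$. Let $G(X)$ be a vector, $P(X)$ an orthogonal projection of $\R^{6N}$, and $\alpha>0$. Let $\cN$ be as in the proof of Proposition \ref{prop:defect}. At each time,
\begin{enumerate}
\item[(a)] $\E\big|\iint q\dd\nu\dd\nu\big|\le C(H+1/N)$;
\item[(b)] $\E\sum_i\big|\int q(x_i,y)\,\nu(\mathrm{d}y)\big|^2\le C(NH+1)$;
\item[(c)] $\E|\cN|\le CN(H+N^{-1/2})$;
\item[(d)] $\E\,G\cdot Y\le\alpha NH+\frac1{2\alpha}\E|G|^2$;
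\item[(e)] $\E|PY|^2\le4NH+2\,\E\tr P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf E$ be the expectation under $(\rho_t\otimes\gamma)^{\otimes N}$. The entropy inequality gives $\E\,\Theta\le NH+\log\mathbf Ee^\Theta$, so it suffices to bound exponential moments.

(a) Centre $q$ with respect to $\rho$ in both variables, obtaining $\bar q$ with $|\bar q|\le4$. Then $N^2\iint q\dd\nu\dd\nu=\Sigma+O(N)$, where
\[
\Sigma=\sum_id_i,\qquad d_i=\sum_{j<i}\big(\bar q(x_i,x_j)+\bar q(x_j,x_i)\big).
\]
Martingale differences satisfy $\|\sum d_i\|_p^2\le(p-1)\sum\|d_i\|_p^2$ for $p\ge2$ \cite{Rio}. Apply this inequality to $d_i$, conditionally on $x_i$, and then to $\Sigma$. We get $\|\Sigma\|_p\le8pN$, so $\mathbf Ee^{c|\Sigma|/N}\le2$ for an absolute constant $c>0$.

(b) Let $Z_i=\int q(x_i,y)\nu(\mathrm{d}y)$. Hoeffding's inequality, conditionally on $x_i$, gives $\mathbf Ee^{cNZ_i^2}\le C$. By convexity, $\mathbf Ee^{c\sum_iZ_i^2}\le C$.

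(c) Let $J$ count the $i$ that have some $j<i$ with $|x_{ij}|\le2r$. Successive conditioning gives $\mathbf Ee^J\le(1+CNr^3)^N$, and $Nr^3=N^{-1/2}$. The same holds with $j>i$, and $|\cN|$ is at most the sum of the two counts.

(d), (e) Given $X$, we have $\mathbf Ee^{G\cdot Y/\alpha}=e^{|G|^2/(2\alpha^2)}$ and $\mathbf Ee^{|PY|^2/4}=2^{\tr P/2}$.
\end{proof}

\section{Regularity of the limit equation}

\begin{lemma}\label{lem:PDE}
Under \textup{\textbf{(A1)}}, system \eqref{eq:limit} has a global solution with $u=\kappa\Phi*(\rho F)\in\bH$. Each $\rho_t$ is a probability density. On $[0,T]\times\R^3$, the functions $\rho$, $u$, $\nabla\log\rho$ and $\partial_t\log\rho$ are bounded together with all their derivatives.
\end{lemma}

\begin{proof}
Since $\log\rho_0$ is Lipschitz and $\rho_0$ is integrable, $\rho_0$ is bounded. Moreover $|\nabla^k\rho_0|\le C_k\rho_0$. The ratio $h=\rho/\rho_0$ must solve $h(0)=1$ and
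\[
\partial_th=\Delta h+(2\nabla\log\rho_0-F-u)\cdot\nabla h+\Big(\frac{\Delta\rho_0}{\rho_0}-\dv F-(F+u)\cdot\nabla\log\rho_0\Big)h,
\]
where $u=\kappa\Phi*(h\rho_0F)$. We have $\|u\|_{C^k_b}\le C_k\|h\|_{C^k_b}$. Duhamel's formula therefore gives a unique local solution in every $C_b^k$ with $k\ge1$, and it is positive.

The mass of $\rho$ is conserved. Since $\dv u=0$, the maximum principle gives $\|\rho_t\|_\infty\le e^{Ct}\|\rho_0\|_\infty$. So $u$ is bounded on $[0,T]$, and the maximum principle for $h$ gives $C^{-1}\le h\le C$. If $h$ is bounded in $C_b^{k-1}$, Duhamel's formula yields
\[
\|h_t\|_{C_b^k}\le1+C_k\int_0^t(t-s)^{-1/2}\|h_s\|_{C_b^k}\dd s .
\]
By induction, $h$ is bounded in every $C_b^k$ on $[0,T]$. Hence the solution is global. The time derivatives are bounded by the equation.
\end{proof}

\end{document}
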